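\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\mov}{\rightsquigarrow}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}

\title[Counting rational points in t-minimal valued fields]{Counting rational points in t-minimal valued fields of any characteristic}
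\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Pila--Wilkie counting theorem, in all dimensions, for every structure on $\QQ_p$, $\CC_p$ or $\CC_\infty$ in which the definable subsets of the line have finite boundary.
This gives an axiomatic counting theorem in every positive characteristic, which applies in particular to rigid subanalytic sets.
It holds uniformly in families, with blocks, and for algebraic points of bounded degree.
The proof neither parametrizes definable sets nor differentiates definable functions.
Instead, we blow up measures to show that a definable set is covered by few boxes of small volume.
\end{abstract}

\maketitle

\section{Introduction}

The counting theorem of Pila and Wilkie says that rational points on a tame subset of $\RR^n$ are sparse away from its semi-algebraic curves.

\begin{theorem}[Pila--Wilkie~\cite{PW}]
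If $X\subset \RR^n$ is definable in an o-minimal expansion of the real field and $\varepsilon>0$, then the transcendental part of $X$ has $O_{X,\varepsilon}(H^\varepsilon)$ rational points of height at most $H$.
\end{theorem}

The hypothesis here is purely topological: a structure on $\RR$ is o-minimal precisely when every definable subset of the line has finite boundary.

The non-Archimedean analogues in the literature assume much more.
Cluckers--Comte--Loeser~\cite{CCL} treat subanalytic sets over $\QQ_p$, and Cluckers--Forey--Loeser~\cite{CFL} make this uniform in the local field, thereby reaching positive characteristics which are large in terms of the set.
In the axiomatic setting of $1$-h-minimality~\cite{CHR}, curves were treated over $\QQ_p$ in~\cite{CHRV}, and over arbitrary valued fields of mixed characteristic by Vermeulen~\cite{V}, who leaves open the higher-dimensional case, blocks, and algebraic points.
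For finite extensions of $\QQ_p$, the higher-dimensional case is the subject of announced work by Cluckers--Halupczok--Vermeulen, see~\cite[Goal Statement\,5.2]{C}.
All of these arguments go through Taylor approximation, which breaks down in characteristic $p$ already for $x\mapsto x^{1/p}$.
In every characteristic, Binyamini--Kato~\cite{BK} count points on affinoid spaces over local fields by means of Noether normalization, and they suggest that a subanalytic version may exist.
Their theorem has been applied to unlikely intersections for Drinfeld modules by Binyamini--Novikov--Saettone~\cite{BNS}, who stress that no counterpart of o-minimality is available there.

In this paper we show that for counting purposes the real axiom can be copied word for word, whatever the characteristic.

\subsection*{Main result}
Fix a prime $p$, and let $(F,E,\pi)$ be either $(\QQ,\QQ_p,p)$ or $(\FF_p(t),\FF_p(\!(t)\!),t)$.
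Let $K$ be a henselian field with a real-valued absolute value, containing $E$ as a valued subfield, and normalized by $|\pi|=1/p$.
The main examples are the finite extensions of $\QQ_p$, the fields $\QQ_p^{\mathrm{unram}}$ and $\CC_p$, and the completed algebraic closure $\CC_\infty$ of $\FF_p(\!(t)\!)$.
Each of these has a countable dense subset.

We equip $K$ with a structure expanding the valued field, and \emph{definable} allows parameters from $K$.
Call $K$ \emph{t-minimal} if every definable subset of $K$ has finite boundary.
The name is borrowed from~\cite{Mathews, J}, but we require nothing of elementary extensions of $K$.

An \emph{algebraic arc} is a non-empty open subset of $C^\sm(K)$, where $C^\sm$ is the smooth locus of an algebraic curve over $K$.
Since $K$ is henselian, an arc has no isolated points.
For $X\subset K^n$, let $X^\tr$ be the set of points of $X$ which lie on no algebraic arc contained in $X$.
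Write $|a|_\infty$ for the usual absolute value of $a\in\ZZ$, respectively for $p^{\deg a}$ if $a\in\FF_p[t]$.
We use the absolute multiplicative height on the algebraic closure of $F$, for which a reduced fraction $a/b$ has height $\max(|a|_\infty,|b|_\infty)$.
Let $X(e,H)$ be the set of points of $X$ all of whose coordinates have degree at most $e$ over $F$ and height at most $H$.

\begin{theorem}\label{thm:main}
Assume that $K$ is t-minimal and has a countable dense subset.
Let $X\subset K^n$ be definable, let $e\geq 1$ and let $\varepsilon>0$.
Then there is a constant $c$ such that for all $H\geq 1$
\[
\#X^\tr(e,H)\leq cH^\varepsilon.
\]
\end{theorem}

Among the t-minimal structures are all C-minimal~\cite{HM1}, P-minimal~\cite{HM2}, dp-minimal~\cite{JSW} and Hensel minimal~\cite{CHRV} ones.
In particular, Theorem~\ref{thm:main} settles the questions from~\cite{V} for the fields $\CC_p$ and $\QQ_p^{\mathrm{unram}}$ singled out there.
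Its main points, however, are that no preparation property is assumed, and that $K$ may have any positive characteristic.
For instance, Lipshitz's rigid subanalytic sets~\cite{L} form a C-minimal structure in every characteristic by Lipshitz--Robinson~\cite{LR}, so that definable subsets of the line are finite Boolean combinations of balls and points.

\begin{corollary}
If $X\subset\CC_\infty^n$ is rigid subanalytic, or more generally definable in a C-minimal structure, then $\#X^\tr(e,H)=O_{X,e,\varepsilon}(H^\varepsilon)$.
\end{corollary}

Here the defining power series may have arbitrary coefficients in $\CC_\infty$, and the points being counted need not lie in a common local field.

The countable dense subset is needed for one purpose only.
Say that a t-minimal $K$ has \emph{exchange} if every definable subset of $K^2$ whose vertical fibres are finite has only finitely many infinite horizontal fibres.
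This follows from the existence of a countable dense subset, see Lemma~\ref{lem:exchange}.
For $X\subset K^n$ and an irreducible $K$-variety $U\subset\Aff^n$, define the \emph{block} $\beta(X,U)$ to be the interior of $X\cap U^\sm(K)$ in $U(K)$.
We will deduce Theorem~\ref{thm:main} from the following analogue of Pila's theorem~\cite{Pila}.

\begin{theorem}\label{thm:blocks}
Assume that $K$ is t-minimal and has exchange.
Let $(X_b)_b$ be a definable family of subsets of $K^n$, let $e\geq 1$ and let $\varepsilon>0$.
Then there is a constant $c$ such that for all $b$ and all $H\geq1$, the set $X_b(e,H)$ is covered by at most $cH^\varepsilon$ blocks $\beta(X_b,U)$ with $\deg U\leq c$.
\end{theorem}

The role of Yomdin--Gromov parametrizations is taken over by a covering theorem.
Let $\cO$ be the valuation ring of $E$.
A \emph{box} in $E^D$ is the image of $\cO^D$ under an invertible affine map over $E$, and its \emph{volume} is its Haar measure, normalized by $\vol \cO^D=1$.
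For $m\geq1$ let $Q(m,D)$ be the least possible sum of the degrees of $D$ distinct non-constant monomials in $m$ variables.
Put $\kappa(m,D)=m/Q(m,D)$ and $\kappa(0,D)=0$.

\begin{theorem}\label{thm:cover}
Assume that $K$ is t-minimal and has exchange.
Let $(Y_b)_b$ be a definable family of subsets of $K^D$ of dimension at most $m$, and let $\kappa>\kappa(m,D)$.
Then there is a constant $c$ such that for all $b$ and all $0<\tau\leq1$, the set $Y_b\cap\cO^D$ is covered by at most $c\tau^{-\kappa}$ boxes of volume at most $\tau$.
\end{theorem}

\subsection*{Proof strategy}
As in~\cite{V}, we only need to control the part of a definable set which rational points can see.
This is its trace on the locally compact field $E$, where measures are available.
\begin{enumerate}
\item If Theorem~\ref{thm:cover} fails, then a limit argument produces a measure $\mu$ on a single definable set $Y$ of dimension at most $m$ such that $\mu(B)\ll(\vol B)^\kappa$ for all boxes $B$.
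Over $\RR$ this is Oberlin's affine curvature condition from harmonic analysis~\cite{Oberlin}, and the exponent $\kappa(m,D)$ appears for smooth manifolds in work of Gressman~\cite{Gressman}.
\item The condition survives suitable affine blow-ups, in the spirit of the tangent measures of Preiss~\cite{Preiss} and the micromeasures of Furstenberg~\cite{Furstenberg}.
We choose $\mu$ so that its finite configurations of points, together with their images under triangular affine maps, have the least possible dimension.
Since a frontier has smaller dimension, this forces $Y$ to be locally homogeneous and self-similar.
\item Up to units close to $1$, the self-similarities have powers of $\pi$ as eigenvalues.
It follows that near each point in the support of $\mu$, the set $Y$ lies in a weighted cone of the same dimension, and from this that $\mu$ gives mass to an algebraic variety of dimension at most $m$.
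On a variety the condition in (1) is impossible.
The use of frontiers to produce one-parameter groups is reminiscent of Peterzil--Steinhorn~\cite{PS}.
\item Finally we apply Theorem~\ref{thm:cover} to a Veronese embedding.
The determinant method of Bombieri--Pila~\cite{BP} and the induction from~\cite{PW,Pila} then give Theorem~\ref{thm:blocks}.
\end{enumerate}

\section{Preliminaries}

From now on $K$ is t-minimal.
So a definable subset of $K$ is infinite if and only if it contains a ball.
Balls are uncountable because $E\subset K$.
Also, $K$ is perfect, since in characteristic $p$ the definable subfield $K^p$ contains a ball and hence equals $K$.

\begin{lemma}\label{lem:exchange}
If $K$ has a countable dense subset then it has exchange.
\end{lemma}

\begin{proof}
Let $X\subset K^2$ be definable with finite vertical fibres, and let $T$ be the definable set of $y$ for which the horizontal fibre $X^y$ is infinite.
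Fix a countable basis of balls.
Every $X^y$ with $y\in T$ contains one of them, and each of them lies in $X^y$ for only finitely many $y$.
So $T$ is countable, and therefore finite.
\end{proof}

For the rest of the paper we assume that $K$ has exchange.
After passing to a reduct we may also assume that the language is countable.
For $x\in K^n$ and $r\in K^\times$ let $B(x,r)$ be the set of $z\in K^n$ with $\max_i|z_i-x_i|\leq|r|$.
The closure of a set $X$ is denoted by $\cl X$ and its \emph{frontier} by $\partial X=\cl X\setminus X$.
The \emph{dimension} of a definable set is the largest $k$ for which some coordinate projection of it to $K^k$ has non-empty interior, and $\dim\emptyset=-\infty$.

Dimension theory of the kind we need is well known, see~\cite{vdD, Mathews, J}.
We include proofs because our hypotheses concern only the structure $K$ itself.
Below, $A\subset K$ is a countable set over which all given data are defined.
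Its algebraic closure $\acl(A)$, the union of the finite $A$-definable subsets of $K$, is again countable.
If $y\in\acl(Ax)\setminus\acl(A)$ for some $x,y\in K$, then $(x,y)$ lies in an $A$-definable set with finite vertical fibres.
By exchange its horizontal fibre at $y$ is finite, so $x\in\acl(Ay)$.
Thus $\acl$ is a pregeometry, and we write $\rk(x/A)$ for the rank of a tuple $x$ over $A$.

Since balls are uncountable, each non-empty open subset of $K^n$ has a point of rank $n$ over any given countable set.
Let $x\in K^n$ and let $z$ be a finite tuple.
Choosing $(x',r)$ of rank $n+1$ over $Az$, with $r$ small and $x'\in B(x,r)$, we find arbitrarily small balls $B(x',r)$ around $x$ such that $\rk(z/Ax'r)=\rk(z/A)$.
We call such a ball \emph{independent of $z$}.

\begin{lemma}\label{lem:generic}
If $x\in K^n$ has rank $n$ over $A$, then $x$ is an interior point of every $A$-definable set $X$ containing it.
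\end{lemma}

\begin{proof}
We use induction on $n$, and write $x=(x',y)$ with $y\in K$.
The boundary of the fibre $X_{x'}$ lies in $\acl(Ax')$, so $X_{x'}$ contains a ball $B$ around $y$, which we take independent of $x'$.
By induction $x'$ is an interior point of $\{z\mid B\subset X_z\}$.
\end{proof}

\begin{lemma}[Dimension theory]\label{lem:dim}
Let $X$ and $Y$ be non-empty definable sets.
\begin{enumerate}
\item We have $\dim X=\max_{x\in X}\rk(x/A)$. The dimension of a finite union is the maximum of the dimensions, and dimension is definable in families.
\item If $f\colon X\to Y$ is a definable surjection whose fibres have dimension at most $k$, then $\dim X\leq\dim Y+k$. If the fibres have dimension at least $k$, then $\dim X\geq \dim Y+k$.
\item If $V$ is an affine algebraic variety then $\dim V(K)\leq\dim V$.
\item We have $\dim\partial X<\dim X$. In particular $\dim\cl X=\dim X$, and $X$ is a Borel set.
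\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from Lemma~\ref{lem:generic} and the definition, and (2) then follows from the additivity of rank.
Item (3) holds because a non-zero polynomial cannot vanish on a ball.

For (4), let $k=\dim X$ and suppose that $x\notin X$ has rank at least $k$.
After permuting coordinates write $x=(x',x'')$, where $x'\in K^k$ has rank $k$.
The fibre $X_{x'}$ is finite by (1), so it is disjoint from some ball $B$ around $x''$ which is independent of $x'$.
By Lemma~\ref{lem:generic} we have $X_z\cap B=\emptyset$ for all $z$ near $x'$, so that $x\notin\cl X$.
This proves the inequality, and $X=\cl X\setminus\partial X$ is Borel by induction on the dimension.
\end{proof}

A map $f\colon X\to Y$ is \emph{open at $x$} if it sends every neighbourhood of $x$ in $X$ onto a neighbourhood of $f(x)$ in $Y$.
If this fails, we call $f(x)$ a \emph{critical value} of $f$.

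\begin{lemma}\label{lem:sard}
The critical values of a definable map $f\colon X\to Y$ between non-empty sets form a definable set of dimension less than $\dim Y$.
\end{lemma}

\begin{proof}
Suppose that $y=f(x)$ has rank $\dim Y$, and let $B$ be a ball around $x$ independent of $y$.
By Lemma~\ref{lem:dim}, $y$ is not in the frontier of $Y\setminus f(X\cap B)$.
It is not in this set either, so $f(X\cap B)$ is a neighbourhood of $y$ in $Y$.
\end{proof}

\begin{lemma}\label{lem:nested}
Let $(W_r)_{r\in K^\times}$ be a definable family of subsets of $K^n$ of dimension at most $\delta$, such that $W_r\subset W_{r'}$ whenever $|r|\leq|r'|$.
Then $\bigcap_r\cl W_r\setminus\bigcap_rW_r$ has dimension less than $\delta$.
\end{lemma}

\begin{proof}
A point $w$ of this set lies in $\partial W_r$ for all small $r$.
Taking such an $r$ outside $\acl(Aw)$ gives $\rk(w/A)=\rk(w/Ar)<\delta$.
\end{proof}

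We now turn to boxes and measures.
Fix $D\geq1$, and let $G$ be the group of invertible affine maps of $K^D$ with lower triangular linear part.
It is a definable topological group, it acts diagonally on tuples of points of $K^D$, and taking diagonal entries gives a continuous homomorphism $\diag\colon G\to(K^\times)^D$.

Boxes are exactly the translates of $\cO$-lattices in $E^D$.
They are compact and open in $E^D$, and a non-empty intersection of two boxes is a box.
By the Hermite normal form, every box can be written as $g\cO^D$, where $g\in G$ is defined over $E$ and the entries of $\diag g$ are powers of $\pi$.
For $v>0$, a bounded set $T\subset E^D$ lies in a box of volume at most $v$ if and only if
\begin{equation}\label{eq:hull}
|\det(x_1-x_0,\ldots,x_D-x_0)|\leq v\quad\text{for all }x_0,\ldots,x_D\in T.
\end{equation}
Indeed, the $\cO$-module generated by $T-x_0$ has a basis consisting of elements of $T-x_0$, and if its rank is less than $D$ then it lies in lattices of arbitrarily small volume.

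A \emph{measure} will always be a Borel probability measure $\mu$ on $E^D$, and $\mu^N$ is its $N$-fold product.
For definable $Y\subset K^D$ we write $\mu(Y)$ for $\mu(Y\cap E^D)$, and similarly for $\mu^N$.
We say that $\mu$ \emph{charges} $Y$ if $\mu(Y)>0$.
In that case the \emph{restriction} $\mu|_Y$ is understood to be rescaled to total mass $1$.

\begin{lemma}\label{lem:fubini}
Let $k,N\geq1$.
If $\mu$ charges no definable set of dimension less than $k$, then $\mu^N$ charges no definable set of dimension less than $Nk$.
\end{lemma}

\begin{proof}
Let $N\geq 2$ and let $Z\subset(K^D)^{N-1}\times K^D$ have dimension less than $Nk$.
The set of $x$ with $\dim Z_x\geq k$ has dimension less than $(N-1)k$, so it is null by induction.
All other fibres $Z_x$ are null, and we conclude by Fubini's theorem.
\end{proof}

\begin{definition}
Let $\kappa>0$.
A measure $\mu$ is \emph{$\kappa$-curved} if there is a constant $C$ such that $\mu(B)\leq C(\vol B)^\kappa$ for every box $B$.
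\end{definition}

A $\kappa$-curved measure has no atoms, and its restrictions are again $\kappa$-curved.
It can also be blown up at any point of its support.

\begin{lemma}[Blow-up]\label{lem:blowup}
Let $\mu$ be $\kappa$-curved and let $a\in\supp\mu$.
Then there are a $\kappa$-curved measure $\nu$ and a sequence $g_1,g_2,\ldots$ in $G$ such that the following hold.
\begin{enumerate}
\item The entries of $\diag g_j$ are powers of $\pi$, and tend to $0$ as $j\to\infty$.
\item If $S$ is a definable set with $\mu^N(S)=1$ and $w\in\supp\nu^N$, then there are $z^j\in S$ with $z^j\to(a,\ldots,a)$ and $g_j^{-1}z^j\to w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M_j$ be the supremum of $\mu(B)/(\vol B)^\kappa$ over all boxes $B\subset a+\pi^j\cO^D$.
It is positive and finite.
Choose such a box $B_j$ for which the ratio is at least $M_j/2$, and write $B_j=g_j\cO^D$ in Hermite normal form.
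Then (1) holds.
Let $\nu_j$ be the image of $\mu|_{B_j}$ under $g_j^{-1}$, which is a measure on $\cO^D$.
For every box $B\subset\cO^D$ we have
\[
\nu_j(B)=\frac{\mu(g_jB)}{\mu(B_j)}\leq\frac{M_j(\vol B_j\cdot\vol B)^\kappa}{\frac12M_j(\vol B_j)^\kappa}=2(\vol B)^\kappa.
\]
Since $\cO^D$ is compact, after passing to a subsequence the $\nu_j$ converge weakly to a measure $\nu$ on $\cO^D$.
Boxes are open and closed, so $\nu$ satisfies the same inequality and is $\kappa$-curved.
In (2), every neighbourhood of $w$ has positive $\nu_j^N$-measure for all large $j$.
It therefore meets $g_j^{-1}(S\cap B_j^N)$, which has $\nu_j^N$-measure $1$.
\end{proof}

\section{Self-similarity}

This section contains the heart of the argument, which is the following reduction from definable sets to algebraic ones.

\begin{proposition}\label{prop:algebraic}
If some $\kappa$-curved measure charges a definable set of dimension at most $m$, then some $\kappa$-curved measure charges $V(K)$ for a $K$-variety $V\subset\Aff^D$ of dimension at most $m$.
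\end{proposition}

We fix $\kappa$ and simply speak of curved measures.
We may assume that $m$ is the least dimension of a definable set charged by a curved measure.
Then $m\geq1$, and definable sets of dimension less than $m$ are null for every curved measure.

Put $N=\dim G+1$.
Let $\delta$ be the least dimension of a $G$-invariant definable set $W\subset(K^D)^N$ such that $\mu^N(W)=1$ for some curved measure $\mu$, and fix such $W$ and $\mu$.
The minimality of $\delta$ will be used in the following form:
\begin{equation}\label{eq:minimal}
\parbox{0.8\textwidth}{if $\nu$ is curved and $Z$ is a $G$-invariant definable set with $\dim Z<\delta$, then $\supp\nu^N\not\subset Z$.}
\end{equation}

If a curved measure is concentrated on a definable set $Y$ of dimension $m$, then its $N$-th power is concentrated on $G\cdot Y^N$.
Hence
\[
\delta\leq Nm+\dim G<N(m+1).
\]
By Lemma~\ref{lem:fubini}, our measure $\mu$ therefore charges a definable set $Y$ of dimension $m$.
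Passing to a restriction of $\mu$ preserves the equality $\mu^N(W)=1$, so we may assume that $\mu(Y)=1$.
The next two lemmas hold for any definable $Y$ with $\dim Y=m$ and $\mu(Y)=1$.

\begin{definition}
For $y,y'\in Y$ and $\gamma\in G$, write $\gamma\colon y\mov y'$ if $\gamma y=y'$ and the sets $\gamma Y$ and $Y$ agree in a neighbourhood of $y'$.
If such a $\gamma$ exists, we call $y$ and $y'$ \emph{equivalent}.
A point $y\in Y$ is \emph{homogeneous} if for every neighbourhood $U$ of the identity in $G$ and for all $y'\in Y$ close enough to $y$, there is an $h\in U$ with $h\colon y\mov y'$.
\end{definition}

These arrows can be composed and inverted, so equivalence is a definable equivalence relation.
We denote the class of $y$ by $[y]$.
Let $R$ be the definable set of all $c=(c_1,\ldots,c_N)\in Y^N$ with the following property: whenever $c=\gamma c'$ with $\gamma\in G$ and $c'\in Y^N$, there is an index $i$ such that $\gamma\colon c_i'\mov c_i$.

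\begin{lemma}\label{lem:rigid}
We have $\mu^N(R)=1$.
\end{lemma}

\begin{proof}
If $c\in Y^N\setminus R$, then there is a $\gamma\in G$ such that every $c_i$ lies in the frontier of the symmetric difference of $Y$ and $\gamma Y$.
This frontier has dimension at most $m-1$, and so
\[
\dim(Y^N\setminus R)\leq\dim G+N(m-1)<Nm.
\]
Now apply Lemma~\ref{lem:fubini}.
\end{proof}

\begin{lemma}\label{lem:one.point}
The set $Y$ has a homogeneous point.
\end{lemma}

\begin{proof}
We first find an equivalence class of dimension $m$.
Let $W_0=W\cap(G\cdot R)$, and for $a\in K^D$ and $r\in K^\times$ consider the $G$-invariant definable sets
\[
W(a,r)=W_0\cap\bigl(G\cdot(Y\cap B(a,r))^N\bigr),\qquad W(a)=\bigcap_rW(a,r).
\]
Let $a\in\supp\mu$ and let $\nu$ be as in Lemma~\ref{lem:blowup}.
Part (2) of that lemma, with $S=W\cap R$, shows that $\supp\nu^N$ is contained in $\bigcap_r\cl W(a,r)$.
This intersection is $G$-invariant and definable, so by~\eqref{eq:minimal} it has dimension at least $\delta$.
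Lemma~\ref{lem:nested} then gives $\dim W(a)=\delta$.

So the definable set $\{a\mid\dim W(a)=\delta\}$ contains $\supp\mu$, and hence has dimension at least $m$.
Consequently $\{(a,w)\mid w\in W(a)\}$ has dimension at least $m+\delta$.
As $\dim W_0\leq\delta$, there is a $w\in W_0$ for which
\[
P=\{a\in K^D\mid w\in W(a)\}
\]
has dimension at least $m$.
Choose $c\in R$ in the orbit of $w$.
If $a\in P$, then this orbit contains tuples $c'\in Y^N$ arbitrarily close to $(a,\ldots,a)$, and for each of them we have $c_i'\in[c_i]$ for some $i$.
Thus $P\subset\bigcup_i\cl[c_i]$, and one of these classes, say $[y_0]$, has dimension $m$.

Now let $T$ be the set of $\gamma\in G$ with $\gamma y_0\in Y$ and $\gamma\colon y_0\mov\gamma y_0$.
The image of the map $f\colon T\to Y\colon\gamma\mapsto\gamma y_0$ is $[y_0]$, so by Lemma~\ref{lem:sard} the map $f$ is open at some $\gamma_0\in T$.
Put $y=\gamma_0y_0$.
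If $U$ is a neighbourhood of the identity, then $f(T\cap U\gamma_0)$ is a neighbourhood of $y$ in $Y$, and for $\gamma\in T\cap U\gamma_0$ we have $\gamma\gamma_0^{-1}\colon y\mov f(\gamma)$.
Hence $y$ is homogeneous.
\end{proof}

\begin{lemma}\label{lem:homogeneous}
The set $Y^h$ of homogeneous points is definable, open in $Y$, and charged by $\mu$.
\end{lemma}

\begin{proof}
Definability is clear.
If $\gamma\colon y\mov y'$, then $\gamma\colon z\mov\gamma z$ for all $z\in Y$ near $y$, so conjugation by $\gamma$ shows that $y'$ is homogeneous whenever $y$ is.
All points of $Y$ near a homogeneous point are equivalent to it, and so $Y^h$ is open in $Y$.

Suppose that $\mu(Y^h)=0$.
The frontier of $Y^h$ has dimension less than $m$, so $Y'=Y\setminus\cl Y^h$ has measure $1$, and therefore dimension $m$.
By Lemma~\ref{lem:one.point} the set $Y'$ has a homogeneous point.
Since $Y'$ is open in $Y$, this point lies in $Y^h$, a contradiction.
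\end{proof}

We replace $Y$ by $Y^h$ and $\mu$ by $\mu|_{Y^h}$, so that from now on every point of $Y$ is homogeneous.
A second blow-up produces contractions.
It is here that we profit from $G$ being triangular, as this lets us read off eigenvalues.

\begin{lemma}\label{lem:contraction}
For every $a\in Y\cap\supp\mu$ there is a $u\in G$ with $u\colon a\mov a$ and
\[
\diag u=(\pi^{\ell_1}\theta_1,\ldots,\pi^{\ell_D}\theta_D),
\]
where the $\ell_r$ are positive integers and $|\theta_r-1|<1$ for all $r$.
\end{lemma}

\begin{proof}
Let $W_1=G\cdot(Y^N\cap W)\subset W$, and consider the surjection
\[
\Phi\colon G\times(Y^N\cap W)\to W_1\colon(\gamma,c)\mapsto\gamma c.
\]
Let $Z$ be the union of $\partial W_1$ and the set of critical values of $\Phi$.
Then $Z$ is $G$-invariant because $\Phi$ is equivariant, and $\dim Z<\delta$ by Lemmas~\ref{lem:dim} and~\ref{lem:sard}.
Take $\nu$ and $g_j$ as in Lemma~\ref{lem:blowup}.
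By~\eqref{eq:minimal} there is a point $w\in\supp\nu^N\setminus Z$, and then there are $z^j\in W\cap R$ with $z^j\to(a,\ldots,a)$ and $g_j^{-1}z^j\to w$.

The points $g_j^{-1}z^j$ lie in $W_1$ and $w\notin\partial W_1$, so we can write $w=\Phi(\gamma,c)$.
As $\Phi$ is open at $(\gamma,c)$, we find $\gamma_j\to\gamma$ in $G$ and $c^j\to c$ in $Y^N$ such that
\[
z^j=g_j\gamma_jc^j.
\]
Because $z^j\in R$, after passing to a subsequence there is an index $i$ such that $g_j\gamma_j\colon c_i^j\mov z_i^j$ for all $j$.
Both $c_i$ and $a$ are homogeneous, so for large $j$ there are $h_j\colon c_i\mov c_i^j$ and $k_j\colon a\mov z_i^j$, where $h_j$ and $k_j$ tend to the identity.
Composing these arrows gives
\[
u_j=k_j^{-1}g_j\gamma_jh_j\colon c_i\mov a.
\]
We have $\diag u_j=\eta_j\diag g_j$, where $\eta_j\to\diag\gamma$ in $(K^\times)^D$.
Fix $j$ so large that for every $l\geq j$, all entries of $\eta_l\eta_j^{-1}$ are at distance less than $1$ from $1$.
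Then take $l$ so large that all entries of $\diag(g_lg_j^{-1})$ are positive powers of $\pi$.
The element $u=u_lu_j^{-1}$ is as desired.
\end{proof}

By a \emph{dilation with centre $a$} we mean a family of affine maps $\chi(s)$ of $K^D$, for $s\in K$, which in suitable affine coordinates with origin $a$ takes the form
\[
\chi(s)(z_1,\ldots,z_D)=(s^{\ell_1}z_1,\ldots,s^{\ell_D}z_D)
\]
with positive integers $\ell_r$.
Note that $\chi(1)$ is the identity and that $\chi(0)$ is constant with value $a$.

\begin{lemma}\label{lem:cone}
For every $a\in Y\cap\supp\mu$ there are a dilation $\chi$ with centre $a$, a ball $\Omega=B(a,\pi^j)$, and a definable set $C\supset Y\cap\Omega$ of dimension at most $m$, such that $\chi(s)C=C$ for all $s\in K^\times$.
\end{lemma}

\begin{proof}
Take $a$ as the origin, so that the map $u$ from Lemma~\ref{lem:contraction} is linear.
Its eigenvalues lie in $K$ and have absolute value less than $1$, so $u^n\to0$.
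There is a ball $\Omega_0$ around the origin with $u(Y\cap\Omega_0)\subset Y$.
Choose $\Omega$ such that $u^n\Omega\subset\Omega_0$ for all $n\geq0$.
Then $u^n(Y\cap\Omega)\subset Y$ for all $n\geq 0$.

Let $\chi(s)$ act as the scalar $s^\ell$ on each generalized eigenspace of $u$ whose eigenvalue has absolute value $|\pi^\ell|$.
Then $u=\chi(\pi)\theta$, where $\theta$ commutes with $\chi$ and has eigenvalues $\theta_1,\ldots,\theta_D$.
We have $(\theta-1)^k\to0$ as $k\to\infty$, and for each fixed $k\geq1$ the integers $\binom{p^n}{k}$ tend to $0$ in $K$ as $n\to\infty$.
The binomial formula therefore shows that $\theta^{p^n}\to1$.

Consider the definable sets
\[
Z=\{(s,z)\in K^\times\times K^D\mid\chi(s)z\in Y\},\qquad C=\{z\mid(0,z)\in\cl Z\}.
\]
We have $\dim Z=m+1$ and $\{0\}\times C\subset\partial Z$, so $\dim C\leq m$.
For $\lambda\in K^\times$ the homeomorphism $(s,z)\mapsto(s/\lambda,\chi(\lambda)z)$ preserves $Z$, whence $\chi(\lambda)C=C$.
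Finally, let $y\in Y\cap\Omega$.
The points $(\pi^{p^n},\theta^{p^n}y)$ lie in $Z$ because $u^{p^n}y\in Y$, and they converge to $(0,y)$.
So $y\in C$.
\end{proof}

It remains to combine the dilations with different centres.

\begin{proof}[Proof of Proposition~\ref{prop:algebraic}]
Only countably many balls $\Omega$ occur in Lemma~\ref{lem:cone}, since their centres lie in $E^D$.
So one ball $\Omega$ serves for all $a$ in a set $P\subset Y\cap\supp\mu$ which is not contained in a null set.
Let $a_1,a_2,\ldots$ be dense in $P$, with corresponding dilations $\chi_i$ and sets $C_i$.
The set $Y\cap\Omega$ contains $P$ and so has positive measure, while the sets $\partial(C_i\setminus Y)$ are null.
Pick a point $y\in Y\cap\Omega$ lying in none of them.
Then for each $i$ the sets $C_i$ and $Y$ agree near $y$.
Hence $\chi_i(s)z\in Y$ whenever $z\in Y$ is close enough to $y$ and $s$ is close enough to $1$.

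For a finite sequence of indices $I=(i_1,\ldots,i_r)$, define the polynomial map
\[
\psi_I\colon\Aff^r\to\Aff^D\colon(s_1,\ldots,s_r)\mapsto\chi_{i_1}(s_1)\cdots\chi_{i_r}(s_r)y,
\]
and let $V_I$ be the Zariski closure of its image, an irreducible variety.
By induction on $r$, the map $\psi_I$ sends a ball around $(1,\ldots,1)$ into $Y$.
On a dense Zariski open subset of $\Aff^r$ its fibres have dimension $r-\dim V_I$.
This subset meets the ball in a definable set of dimension $r$, so Lemma~\ref{lem:dim} yields $r\leq m+(r-\dim V_I)$.
In other words, $\dim V_I\leq m$.

Choose $I$ with $\dim V_I$ maximal, and let $i$ be any index.
Setting the first variable equal to $1$ shows that $V_I\subset V_{(i,I)}$, so these two varieties coincide.
Setting it equal to $0$ then shows that $a_i\in V_I(K)$.
As $V_I(K)$ is closed it contains $P$, and so it is charged by $\mu$.
\end{proof}

\section{Coverings}

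On algebraic varieties, curved measures are controlled by the usual determinant estimate.

\begin{lemma}\label{lem:no.curved}
If $\kappa>\kappa(m,D)$, then no $\kappa$-curved measure charges a definable set of dimension at most $m$.
\end{lemma}

\begin{proof}
Otherwise, Proposition~\ref{prop:algebraic} gives a $\kappa$-curved measure $\mu$ charging a $K$-variety of dimension at most $m$.
The ideal of polynomials vanishing on a subset of $E^D$ commutes with extension of the base field.
So the Zariski closure over $E$ of such a subset is geometrically reduced, and has the same dimension as its Zariski closure over $K$.
Let $V$ be an irreducible $E$-variety of least dimension $k$ for which $\mu(V(E))>0$.
Then $1\leq k\leq m$, and $V(E)$ is Zariski dense in $V$.
Hence $V$ is generically smooth, and its non-smooth locus is null.
By the implicit function theorem, $V^\sm(E)$ is covered by countably many sets $\varphi(\cO^k)$, where $\varphi$ is a $D$-tuple of power series over $E$ with coefficients tending to $0$.
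Fix a $\varphi$ whose image has positive measure.

For $x\in\cO^k$ and $j\geq1$ we can expand
\[
\varphi(x+\pi^jz)=\varphi(x)+\sum_{\alpha\neq0}\pi^{j|\alpha|}z^\alpha v_\alpha,
\]
where $|\alpha|$ is the degree of $z^\alpha$ and the vectors $v_\alpha\in E^D$ are bounded independently of $x$ and $\alpha$.
Expand a determinant as in~\eqref{eq:hull} for the set $\varphi(x+\pi^j\cO^k)$ by multilinearity.
Only terms involving $D$ distinct exponents $\alpha$ survive, so this set lies in a box of volume $O(p^{-jQ(k,D)})$.
There are $p^{jk}$ cosets of $\pi^j\cO^k$ in $\cO^k$, and thus
\[
0<\mu(\varphi(\cO^k))=O\bigl(p^{j(k-\kappa Q(k,D))}\bigr).
\]
Letting $j\to\infty$ gives $\kappa\leq k/Q(k,D)\leq\kappa(m,D)$, a contradiction.
\end{proof}

Uniformity in families now comes from the compactness of the space of measures on $\cO^D$.

\begin{lemma}\label{lem:one.step}
Let $(Y_b)_b$ and $\kappa$ be as in Theorem~\ref{thm:cover}.
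Then there is a constant $0<\tau_0<1$ with the following property.
For every $b$, every $g\in G$ and every measure $\lambda$ with $\lambda(gY_b\cap\cO^D)=1$, there is a box $B\subsetneq\cO^D$ with $\vol B\geq\tau_0$ and $\lambda(B)>(\vol B)^\kappa$.
\end{lemma}

\begin{proof}
If not, then there are such measures $\lambda_j$ with $\lambda_j(B)\leq(\vol B)^\kappa$ for all boxes $B\subset\cO^D$ of volume at least $1/j$.
A subsequence converges weakly, and its limit $\mu$ is $\kappa$-curved.
Let $l$ be the length of the tuple $b$, take $N>l+\dim G$, and let $W$ be the closure of the definable set $\bigcup_{g,b}(gY_b)^N$.
Then
\[
\dim W\leq l+\dim G+Nm<N(m+1).
\]
Since $W$ is closed and $\lambda_j^N(W)=1$ for all $j$, we have $\mu^N(W)=1$.
By Lemma~\ref{lem:fubini}, $\mu$ charges a definable set of dimension at most $m$.
This contradicts Lemma~\ref{lem:no.curved}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
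Let $\lambda$ be a measure with $\lambda(Y_b\cap\cO^D)=1$.
We construct a decreasing sequence of boxes, starting from $B_0=\cO^D$.
Given $B_i=g\cO^D$ in Hermite normal form, apply Lemma~\ref{lem:one.step} to the image of $\lambda|_{B_i}$ under $g^{-1}$, and let $B_{i+1}$ be the image under $g$ of the resulting box.
Then
\[
\tau_0\leq\frac{\vol B_{i+1}}{\vol B_i}\leq\frac1p\qquad\text{and}\qquad\lambda(B_i)\geq(\vol B_i)^\kappa
\]
for all $i$.
One of these boxes has volume in the interval $[\tau\tau_0,\tau]$, and hence measure at least $(\tau\tau_0)^\kappa$.

Let $j$ be the least integer with $p^{-j}\leq\tau\tau_0$.
A box in $\cO^D$ of volume at least $\tau\tau_0$ is a union of cosets of $\pi^j\cO^D$.
So it is enough to cover, by boxes in $\cO^D$ with volume in $[\tau\tau_0,\tau]$, a set $S\subset Y_b\cap\cO^D$ of representatives for the cosets which meet $Y_b\cap\cO^D$.
Taking for $\lambda$ the uniform measure on the points of $S$ which are not yet covered, each new box removes a proportion at least $(\tau\tau_0)^\kappa$ of them.
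As $\#S\leq p^{jD}$, the number of boxes needed is at most
\[
1+(\tau\tau_0)^{-\kappa}jD\log p=O\bigl(\tau^{-\kappa}\log(2/\tau)\bigr),
\]
uniformly in $b$.
The logarithm disappears if we run the argument with a slightly smaller $\kappa$.
\end{proof}

\section{Determinant method}

After a Veronese embedding, the rational points of bounded height in a box of small volume lie on a single hypersurface.

\begin{lemma}\label{lem:hypersurfaces}
Let $k\geq1$, let $(Z_b)_b$ be a definable family of subsets of $K^k$ of dimension less than $k$, and let $\varepsilon>0$.
Then there are constants $c$ and $d$ such that for all $b$ and all $H\geq1$, the set $Z_b(1,H)$ is contained in at most $cH^\varepsilon$ hypersurfaces of degree at most $d$.
\end{lemma}

\begin{proof}
Every point of $F^k$ is moved into $\cO^k$ by inverting some of its non-zero coordinates.
Such an inversion preserves heights, does not increase dimensions, and multiplies the degree of a hypersurface by at most $k$.
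So it suffices to treat the points of $Z_b(1,H)\cap\cO^k$.

For $d\geq1$ let $D=\binom{k+d}{k}-1$, and let $v\colon K^k\to K^D$ be given by all non-constant monomials of degree at most $d$.
There are at most $r^m$ monomials of degree less than $r$ in $m\geq 1$ variables, so
\[
Q(m,D)\geq\tfrac D2\bigl\lfloor(D/2)^{1/m}\bigr\rfloor.
\]
For $k\geq2$ this gives $\kappa(k-1,D)\,dD=O_k(d^{-1/(k-1)})$, while for $k=1$ the left-hand side is zero.
We may therefore fix $d$ and $\kappa>\kappa(k-1,D)$ such that $\kappa kd(D+1)\leq\varepsilon$.

Let $x_0,\ldots,x_D\in F^k\cap\cO^k$ have coordinates of height at most $H$, and let $\Delta$ be the determinant with rows $(1,v(x_i))$.
Multiply the $i$-th row by the $d$-th power of the product of the denominators of $x_i$.
The new determinant $\Delta'$ lies in $\ZZ$, respectively in $\FF_p[t]$, and satisfies $|\Delta'|_\infty\leq M$, where $M=(D+1)!\,H^{kd(D+1)}$.
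So if $\Delta\neq0$ then
\[
|\Delta|\geq|\Delta'|\geq|\Delta'|_\infty^{-1}\geq M^{-1}.
\]
By~\eqref{eq:hull}, $\Delta$ must vanish as soon as all $v(x_i)$ lie in one box of volume at most $\tau=1/(2M)$.
Hence the points of $Z_b(1,H)\cap\cO^k$ which $v$ maps into such a box lie on a hypersurface of degree at most $d$.
By Theorem~\ref{thm:cover} the set $v(Z_b)\cap\cO^D$ is covered by $O(M^\kappa)=O(H^\varepsilon)$ of these boxes, uniformly in $b$.
\end{proof}

For the induction we use two standard facts about irreducible $K$-varieties $V\subset\Aff^n$ of degree at most $d_0$, recalling that $K$ is perfect.
First, $V^\sm$ is Zariski dense in $V$.
Second, the ideal of $V$ is generated in degrees bounded in terms of $n$ and $d_0$.
By the Jacobian criterion, the sets $V(K)$ and $V^\sm(K)$ therefore belong to a definable family depending only on $n$ and $d_0$.

\begin{proof}[Proof of Theorem~\ref{thm:blocks}]
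As in~\cite{Pila}, we encode algebraic numbers by their minimal polynomials.
Let $\Sigma\subset\Aff^n\times\Aff^{ne}$ be the algebraic set of pairs $(x,a)$ with
\[
x_i^e+a_{i,1}x_i^{e-1}+\cdots+a_{i,e}=0\qquad(i=1,\ldots,n),
\]
and let $\pr$ be the projection $(x,a)\mapsto x$.
Multiplying the monic minimal polynomial of each $x_i$ by a power of the variable, we lift every $x\in X_b(e,H)$ to a point $(x,a)\in\Sigma(K)$ for which the $a_{i,j}$ lie in $F$ and have height at most $(2H)^e$.
Let $S=S(b,H)$ be the set of these lifts.

We prove the following claim by induction on $k$.
For all $d_0$ and $\varepsilon>0$ there is a constant $c$ such that for all $b$ and $H$, and for every irreducible $K$-variety $V\subset\Sigma$ of dimension $k$ and degree at most $d_0$, the set $\pr(S\cap V)$ is covered by at most $cH^\varepsilon$ blocks $\beta(X_b,U)$ with $\deg U\leq c$.
Applying this to the irreducible components of $\Sigma$ will prove the theorem.

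If $k=0$ then $\pr(S\cap V)$ is empty or consists of one point $x$, and $\beta(X_b,\{x\})=\{x\}$.
So let $k\geq1$.
The Zariski closure $U$ of $\pr(V)$ is irreducible of degree at most $d_0$.
We use the block $\beta(X_b,U)$, and are left with the points of $S$ in
\[
Z=\{z\in V(K)\mid\pr(z)\in X_b\setminus\beta(X_b,U)\}.
\]
The set $\pr(Z)$ is contained in the union of $U(K)\setminus U^\sm(K)$ and $\partial(U(K)\setminus X_b)$, so its dimension is less than $\dim U$.
Away from a proper closed subset of $V$, the fibres of $\pr|_V$ have dimension $k-\dim U$.
Lemma~\ref{lem:dim} therefore shows that $\dim Z<k$.

Since $\Sigma$ is finite over $\Aff^{ne}$, some $k$ of the coordinates $a_{i,j}$ are algebraically independent on $V$.
Let $q$ be the projection onto these coordinates.
As $b$ and $V$ vary, the sets $q(Z)$ belong to one definable family of subsets of $K^k$ of dimension less than $k$.
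By Lemma~\ref{lem:hypersurfaces}, applied with exponent $\varepsilon/(2e)$ and height $(2H)^e$, the set $q(S\cap Z)$ lies on $O(H^{\varepsilon/2})$ hypersurfaces of degree at most some $d$.
Here $d$ and the implied constant are independent of $b$, $H$ and $V$.
The preimage of such a hypersurface does not contain $V$.
By B\'ezout's theorem it meets $V$ in at most $dd_0$ irreducible varieties, each of dimension $k-1$ and degree at most $dd_0$.
The induction hypothesis, with $dd_0$ and $\varepsilon/2$, now proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:exchange} we may apply Theorem~\ref{thm:blocks} to $X$.
Let $x$ be a point of a block $\beta(X,U)$ with $\dim U\geq1$.
An affine subspace through $x$ of codimension $\dim U-1$ which is transversal to $U$ at $x$ cuts out, near $x$, a smooth algebraic curve.
So $x$ lies on an algebraic arc contained in $X$.
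Hence $X^\tr(e,H)$ is covered by the blocks with $\dim U=0$, and each of these has at most one point.
\end{proof}

We close by pointing out three limitations of the method.
First, the limits taken in $E$ have to be limits in $K$ as well, which is why we assume that $K$ contains $E$ and has a real-valued absolute value.
In particular, we do not recover the theorem for curves from~\cite{V} when the value group has higher rank.
Second, $\FF_p(\!(t)\!)$ is imperfect and so is not itself t-minimal.
Our results apply to the traces on this field of sets definable in $\CC_\infty$, but they do not allow quantifiers ranging over it.
Finally, the constant $\tau_0$ in Lemma~\ref{lem:one.step} comes from compactness, so the proof gives no effective value for $c$.

\end{document}
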